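\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage[section]{algorithm}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{keyremark}[theorem]{Key Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\bigO{\mathcal{O}}
\def\softO{\widetilde{\mathcal{O}}}
\def\ii{\mathbf{i}}
\def\eps{\varepsilon}
\def\smin{\sigma_{\min}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\mathrm{Re}\,}

\title{Solving Wilkinson's Problem\\ in Nearly Matrix Multiplication Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wilkinson's problem asks for the distance from an $n\times n$ matrix to the matrices with a multiple eigenvalue. We give a globally convergent algorithm that computes this distance, and a matrix attaining it, to accuracy $\eps$ in an expected $\bigO(n^\omega\log^{c}(n/\eps))$ bit operations, for any $\omega$ above the exponent of matrix multiplication. No genericity assumption is made. Up to logarithmic factors, this is the best known cost of computing the eigenvalues themselves. The method combines a 2D level-set test for connectivity with a local compression theorem for resolvents.
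\end{abstract}

\noindent
\textbf{Notation:} $\|\cdot\|$ and $\|\cdot\|_F$ are the spectral and Frobenius norms, $\sigma_1\geq\sigma_2\geq\cdots$ are singular values, and $\Lambda(\cdot)$ is the spectrum. An \emph{isometry} is a matrix with orthonormal columns, and \emph{rational} means having entries in $\mathbb{Q}(\ii)$. We write $\{g<\gamma\}$ for $\{z\in\C: g(z)<\gamma\}$. The constant $\omega\leq 3$ exceeds the exponent of matrix multiplication, and $\softO$ hides powers of $\log(n/\eps)$.

\section{Introduction}
Let $A\in\C^{n\times n}$ with $n\geq2$. The eigenvalue problem for $A$ is ill posed when two eigenvalues coincide, and so a basic measure of its sensitivity is the \emph{Wilkinson distance}
\begin{equation}
w(A)=\min\{\|\Delta\| : A+\Delta \text{ has a multiple eigenvalue}\},
\end{equation}
which is also the distance to the defective matrices. The problem of determining $w(A)$ goes back to Wilkinson \cite{Wil65,Wil84}; see \cite{Dem87} for its role in conditioning and \cite{NP26} for a recent survey. The function $w$ is 1-Lipschitz, and truncating a singular value decomposition shows that
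\begin{equation}\label{eq:second}
w(A)\leq\sigma_{n-1}(A-zI)\qquad\text{for all }z\in\C.
\end{equation}

Malyshev \cite{Mal99} expressed $w(A)$ as a nonconvex min-max problem. Alam and Bora \cite{AB05} then proved that $w(A)$ is the lowest level $\gamma$ at which components of the pseudospectrum $\{f<\gamma\}$ coalesce, where
\begin{equation}
f(z)=\smin(A-zI),
\end{equation}
and they posed the problem of finding an efficient and reliable method to compute it.

The methods proposed since then include Newton iterations \cite{ABBO11,AFS14}, a mountain pass algorithm \cite{LP11}, gradient flows \cite{BGMN15}, and Riemannian optimization \cite{NNP25}. These are local methods, and they do not certify that the lowest saddle point of $f$ has been found. Indeed, \cite{LP11} gives examples where a natural heuristic selects the wrong pair of eigenvalues. Global guarantees have been far more expensive. For Lipschitz-based searches (cf.\ \cite{Men11}), the worst-case bounds grow like a power of $1/\eps$. Symbolic elimination is also possible \cite{UKG23}, but a level curve of $f$ has degree $2n$ and coefficients with $\softO(n)$ bits. The best published bound known to us for the topology of such a curve is $\softO(n^6)$ bit operations \cite{DDR22}.

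In this paper, we show that the global problem can be solved at essentially the cost of one eigendecomposition.

\begin{theorem}\label{thm:main}
There is a randomized algorithm which, given any $A\in\C^{n\times n}$ with $\|A\|\leq1$ and $\eps\in(0,1)$, returns
\begin{itemize}
\item[(a)] a number $\widetilde w$ with $|\widetilde w-w(A)|\leq\eps$, and
\item[(b)] a rational matrix $\widehat A$ that has a multiple eigenvalue and satisfies $\|A-\widehat A\|_F\leq w(A)+\eps$.
\end{itemize}
The output is always correct, and the expected number of bit operations is $\softO(n^\omega)$.
\end{theorem}

With classical matrix multiplication, the cost is $\softO(n^3)$. If $w(A)>0$, relative accuracy $\eps$ is obtained by repeatedly halving the tolerance, which replaces $\eps$ by $\eps w(A)$ inside the logarithms.

We proceed as follows. In \S\ref{sec:prior}, we recall the 2D level-set tests of Gu and Mitchell, which decide whether a sublevel set is nonempty. In \S\ref{sec:test}, we show that the same pairs of level-set points can decide connectivity, which already gives $w(A)$ with $\bigO(n^6)$ work per iteration. In \S\ref{sec:compress}, we prove a compression theorem for matrix polynomials with few large singular values. We use it in \S\ref{sec:fast} to replace one test of order $n$ by $\softO(n)$ tests of order $\softO(1)$, proving part (a). Part (b) is proved in \S\ref{sec:nearest}, and we conclude in \S\ref{sec:conclusion}. Rounding errors are treated in Appendix~\ref{apdx}.

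We will rely on two known theorems.

\begin{theorem}[\cite{AB05,ABBO11}]\label{thm:ab}
Let $A$ have $n$ distinct eigenvalues.
\begin{itemize}
\item[(a)] If $\gamma>w(A)$, then some component of $\{f<\gamma\}$ contains two eigenvalues. If some component does, then $\gamma\geq w(A)$.
\item[(b)] There exist $z\in\C$ and orthonormal $u,v$ with $(A-zI)v=w(A)u$ and $(A-zI)^*u=w(A)v$.
\end{itemize}
\end{theorem}

An eigenvalue with orthogonal left and right eigenvectors is multiple. Thus in (b), $z$ is a multiple eigenvalue of $A-w(A)uv^*$, and $w(A)$ is also the distance in the Frobenius norm.

\begin{theorem}[\cite{BGKS23,Sha24}]\label{thm:eig}
Let $\|A\|\leq 1$. With $\softO(n^\omega)$ bit operations, randomized algorithms compute
\begin{itemize}
\item[(a)] with probability at least $1-14/n$, a matrix $X$ and a diagonal $D$ such that $\|A-XDX^{-1}\|\leq\eps$ and $\|X\|\|X^{-1}\|\leq32n^{2.5}/\eps$;
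\item[(b)] if $A$ is Hermitian, with probability at least $\tfrac12$, a matrix $U$ and a real diagonal $D$ such that $\|A-UDU^*\|\leq\eps$ and $\|U^*U-I\|\leq\eps$.
\end{itemize}
\end{theorem}

\section{Level-set tests for global minimization}\label{sec:prior}
Given $B\in\C^{m\times m}$ and a matrix $C$ with $m$ columns, we call
\begin{equation}\label{eq:model}
g(z)=\smin\begin{bmatrix}B-zI\\ C\end{bmatrix}
\end{equation}
a \emph{model of order $m$}. It is 1-Lipschitz, tends to infinity with $|z|$, and depends on $C$ only through $C^*C$. Its minimum is a distance to uncontrollability. Gu \cite{Gu00} observed that if $\min g\leq\mu-\eta/2$, then the $\mu$-level set meets its own translate by $\eta$. Such pairs of points can be located by eliminating one coordinate with a Sylvester equation. The result is a test that returns either an upper or a lower bound for $\min g$, and trisection \cite{BLO04} turns it into a convergent iteration.

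Mitchell \cite{Mit20} developed this idea into globally convergent algorithms for Kreiss constants, and his form of the test is our starting point. He considers pairs of general orientation, including vertical ones, and uses the large eigenvalue problem only to produce a finite list of vertical lines. Each line is then examined separately with a Hamiltonian eigenvalue problem, as in \cite{Bye88}, and the pairs themselves are never identified.

These tests do not apply directly to $w(A)$, since $\{f<\gamma\}$ is nonempty for every $\gamma>0$. We need to know how its slices are connected from one line to the next. Moreover, the topology of the slices can change between consecutive lines, because holes and branches thinner than $\eta$ may appear without creating a pair. We therefore need an invariant that is insensitive to such events.

\section{A 2D level-set test for connectivity}\label{sec:test}

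\begin{theorem}\label{thm:test}
Given a model $g$ of order $m$, numbers $\gamma,\eta>0$, and a finite set $P\subset\{g<\gamma\}$, one can compute a partition of $P$ such that
\begin{itemize}
\item[(a)] points in the same component of $\{g<\gamma\}$ are in the same class;
\item[(b)] points in the same class are in the same component of $\{g<\gamma+3\eta\}$.
\end{itemize}
For rational data, the bit cost is polynomial in the size of $(B,C^*C,\gamma,\eta,P)$. If dense eigenvalue computations are counted as exact operations of cubic cost, the work is $\bigO(m^6+|P|m^4)$.
\end{theorem}

\begin{corollary}
Under the latter convention, for $A$ with distinct eigenvalues, one can certify either $w(A)\geq\gamma$ or $w(A)\leq\gamma+3\eta$ with $\bigO(n^6)$ work.
\end{corollary}

The corollary follows from Theorem~\ref{thm:ab}(a) by taking $g=f$ and $P=\Lambda(A)$. The proof of the theorem requires some preparation.

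\subsection{Locating vertical pairs}
Fix $\mu>0$, let $z=x+\ii y$, and consider the Hamiltonian matrix
\begin{equation}\label{eq:ham}
H(x)=\begin{bmatrix}B-xI&-I\\ \mu^2I-C^*C&xI-B^*\end{bmatrix}.
\end{equation}
The equation $H(x)\begin{bsmallmatrix}v\\u\end{bsmallmatrix}=\ii y\begin{bsmallmatrix}v\\u\end{bsmallmatrix}$ says that $u=(B-zI)v$ and $(B-zI)^*u+C^*Cv=\mu^2v$. Thus $\ii y\in\Lambda(H(x))$ if and only if $\mu$ is a singular value of the matrix in \eqref{eq:model}. In particular, $g=\mu$ has at most $2m$ solutions on any vertical line. Horizontal lines are treated by replacing $B$ with $\ii B$.

If $g(z)=g(z+\ii\eta)=\mu$, then two eigenvalues of $H(x)$ differ by $\ii\eta$, so
\begin{equation}\label{eq:sylv}
H(x)F-FH(x)=\ii\eta F
\end{equation}
has a nonzero solution. Partition $F$ into $m\times m$ blocks. The only terms of \eqref{eq:sylv} involving $x$ are $-2xF_{12}$ and $2xF_{21}$, in the off-diagonal blocks. The diagonal blocks express
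\[
BF_{11}-F_{11}B-\ii\eta F_{11}\qquad\text{and}\qquad F_{22}B^*-B^*F_{22}-\ii\eta F_{22}
\]
linearly in $F_{12}$ and $F_{21}$. Call $\eta>0$ \emph{admissible} if no two eigenvalues of $B$ differ by $\ii\eta$. Both of these Sylvester operators are then invertible. Eliminating $F_{11}$ and $F_{22}$, as in \cite{GMO06}, leaves a standard eigenvalue problem of order $2m^2$ for $x$. Let $\Xi$ be the set of its real eigenvalues. On a vertical line with abscissa outside $\Xi$, no two solutions of $g=\mu$ are exactly $\eta$ apart.

\subsection{An invariant of strips without pairs}
Two distinct vertices of a finite graph are \emph{twins} if they have the same closed neighborhood. Delete pairs of twins, one pair at a time, until the remaining graph has none, and let $\nu$ be the number of vertices left.

\begin{lemma}\label{lem:twins}
The number $\nu$ does not depend on the choices made. Consequently, it is unchanged by deleting a pair of twins, is additive over disjoint unions of graphs, and has the same parity as the number of vertices.
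\end{lemma}
\begin{proof}
Use induction on the number of vertices, and compare two different first moves. If the two pairs are disjoint, each is still a pair of twins after the other is deleted, so both moves can be continued to the same graph. If the pairs are $\{a,b\}$ and $\{b,c\}$, then $a$ and $c$ are twins, and the two resulting graphs are isomorphic. In both cases, the induction hypothesis gives the same count.
\end{proof}

We regard a finite subset of $\R$ as a graph by joining points less than $\eta$ apart. For $x\notin\Xi$, let $\mathcal{Y}_x$ be the set of $y$ at which $g(x+\ii y)-\mu$ changes sign. Call $z=x+\ii y$ \emph{low} if $g(z)<\mu-\eta/2$ and \emph{high} if $g(z)>\mu+\eta/2$. In either case, define its \emph{label} by
\begin{equation}
\ell(z)=\nu\big(\mathcal{Y}_x\cap(-\infty,y)\big).
\end{equation}
As $g$ is 1-Lipschitz, all points of $\mathcal{Y}_x$ are more than $\eta/2$ from $y$, so no edge passes over $y$. By Lemma~\ref{lem:twins}, labels are therefore nondecreasing up each vertical line. They are odd at low points and even at high points.

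\begin{lemma}\label{lem:label}
Let $\mathcal{I}$ be a compact interval disjoint from $\Xi$, and let $\mathcal{S}=\mathcal{I}+\ii\R$.
\begin{itemize}
\item[(a)] The label is locally constant on the set of low and high points of $\mathcal{S}$.
\item[(b)] Low points of $\mathcal{S}$ with equal labels lie in the same component of $\{g\leq\mu+\eta/2\}$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $x_0+\ii y_0\in\mathcal{S}$ be low or high, and let $t_1,\ldots,t_q$ be the zeros of $g(x_0+\ii\,\cdot)-\mu$. No two of them differ by $\eta$. Hence there are disjoint closed intervals $\mathcal{J}_i$, centered at $t_i$, shorter than $\eta$, and avoiding $y_0$, such that adjacency of a point of $\mathcal{J}_i$ to a point of $\mathcal{J}_j$ depends only on $i$ and $j$.

Since $g$ is continuous and tends to infinity, for $x$ near $x_0$ all zeros of $g(x+\ii\,\cdot)-\mu$ lie in these intervals, and the signs at their endpoints are unchanged. Thus $|\mathcal{Y}_x\cap\mathcal{J}_i|$ is odd if $t_i\in\mathcal{Y}_{x_0}$ and even otherwise. The points of $\mathcal{Y}_x\cap\mathcal{J}_i$ are mutual twins. For $y$ near $y_0$, deleting them in pairs turns $\mathcal{Y}_x\cap(-\infty,y)$ into a graph isomorphic to $\mathcal{Y}_{x_0}\cap(-\infty,y_0)$.

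(b) Let $k$ be the label of a low point. Points far down in $\mathcal{S}$ are high and have label 0. Points far up are high and, by (a), have a common label, which exceeds $k$ by monotonicity and parity. Therefore
\begin{align*}
a(x)&=\sup\{y: x+\ii y\text{ is high with label less than }k\},\\
b(x)&=\inf\{y: x+\ii y\text{ is high with label greater than }k\}
\end{align*}
are bounded on $\mathcal{I}$, and $a\leq b$. By (a), the two sets of high points appearing here are open in $\mathcal{S}$, so $a$ is lower and $b$ is upper semicontinuous. Hence $\{x+\ii y: x\in\mathcal{I},\ a(x)\leq y\leq b(x)\}$ is compact. It projects onto $\mathcal{I}$ with connected fibers, and so it is connected. It contains no high point, again by openness, and it contains every low point with label $k$, by monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Decreasing $\eta$ only strengthens the claim, and one of $\eta/j$, $1\leq j\leq m^2$, is admissible. So assume that $\eta$ is admissible, and compute $\Xi$ for $\mu=\gamma+2\eta$. Choose $\bigO(m^2+|P|)$ vertical lines that include the lines through the points of $P$, with the outermost two enclosing $\{g<\gamma\}$. Do so in such a way that each closed strip between consecutive lines either is \emph{free}, meaning that it misses $\Xi$, or has width at most $\eta$.

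Form a graph whose vertices are the maximal segments of these lines on which $g<\gamma+\eta$. All points of these segments are low. For a free strip, join any two vertices on its boundary that have the same label. For any other strip, join two vertices on opposite sides if their projections to the imaginary axis overlap. Each point of $P$ lies in a vertex, and we partition $P$ according to the components of the graph.

Adjacent vertices lie in the same component of $\{g<\gamma+3\eta\}$, by Lemma~\ref{lem:label}(b) for a free strip and by the Lipschitz property otherwise. This proves (b).

For (a), take a polygonal path in $\{g<\gamma\}$ between two points of $P$. Cut it into finitely many arcs, each lying in one strip and having both ends on its boundary. In a free strip, the label is constant along the arc, so its ends lie in equal or adjacent vertices. In any other strip, project the arc horizontally onto both sides. Each projection is connected and lies in $\{g<\gamma+\eta\}$, hence within one vertex. These two vertices are adjacent and contain the ends of the arc.

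Computing $\Xi$ is $\bigO(m^6)$ work. Each line requires the eigenvalues of \eqref{eq:ham} at two levels, $\bigO(m)$ evaluations of $g$, and the reduction of a graph with at most $2m$ vertices, which is $\bigO(m^4)$ work. For rational data, we take rational lines. Every step then consists of rational linear algebra, or of isolating and comparing real roots of univariate rational polynomials. These can be done exactly in polynomial time \cite{BPR06}.
\end{proof}

\section{Compressing matrix polynomials}\label{sec:compress}
To lower the cost, we will apply Theorem~\ref{thm:test} only to models of very small order. These come from the following result, in which the low-rank term will account for nearby poles of the resolvent. Throughout this section, $L\geq4$ is an integer, $\tau=2^{-L}$, and $T(\zeta)=\sum_{l=0}^dT_l\zeta^l$ is an $n\times m$ matrix polynomial with
\[
\|T(\zeta)\|\leq2^L\qquad\text{for }|\zeta|\leq2.
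\]

\begin{theorem}\label{thm:compress}
Given $X_0\in\C^{n\times k}$ and $Y_0\in\C^{m\times k}$, the construction below does one of the following.
\begin{itemize}
\item[(i)] It certifies that $\sigma_{k+2}(T(\zeta))>1$ for some $|\zeta|\leq2$.
\item[(ii)] It returns an isometry $W$ with $\bigO((k+1)(d+1)L^4)$ columns such that, for every $G=T(\zeta)+X_0\Gamma Y_0^*$ with $|\zeta|\leq\tfrac12$ and $\Gamma\in\C^{k\times k}$,
\[
1+3\tau\leq\|G\|\leq2^L\quad\Longrightarrow\quad\|GW\|\geq1+2\tau.
\]
\end{itemize}
\end{theorem}

No gap between singular values is assumed, and arbitrarily many of them may lie just below 1. The main step is the next lemma. If $T$ expands only a few directions at each point, it produces a single subspace of small codimension on which $T$ is almost contractive throughout a smaller disk. It can be viewed as a matrix counterpart of the Denjoy--Carleman--Ahlfors principle that a subharmonic function with many disjoint tracts must grow rapidly \cite[Chapter~8]{Hay89}.

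\begin{lemma}\label{lem:deflate}
Let $r\geq1$, $s=3L$, and let $N_0$ be an isometry with $m$ rows. One can either certify that $\sigma_{r+1}(T(\zeta))>1$ for some $|\zeta|\leq2$, or construct an isometry $N$, whose range is a subspace of codimension at most $32rs^2$ in that of $N_0$, such that
\[
\|T(\zeta)N\|^2\leq1+\tau\qquad\text{for }|\zeta|\leq1.
\]
\end{lemma}
\begin{proof}
Let $\rho_j=2-j/s$ and $\alpha_j=2^{2L-j}$. We construct isometries $N_j$, losing at most $32rs$ columns at each step, such that
\begin{equation}\label{eq:halve}
\|T(\zeta)N_j\|^2\leq1+\alpha_j\qquad\text{for }|\zeta|\leq\rho_j.
\end{equation}
This holds for $j=0$, and $N=N_s$ proves the lemma.

We first discretize the Poisson formula. Let $K=d+8s^2$ and $\psi(u)=1+2\,\Re\sum_{l=1}^Ku^l$. For $|u|\leq1-\tfrac1{2s}$, the untruncated series equals $\Re\tfrac{1+u}{1-u}\geq\tfrac1{4s}$, while the omitted tail has modulus at most $4s\,\mathrm{e}^{-4s}\leq\tfrac1{4s}$. Together with the triangle inequality, this gives $0\leq\psi(u)\leq4s$. Let $\zeta_1,\ldots,\zeta_J$ be $J=2K+1$ equally spaced points on $|\zeta|=\rho_j$. For $|\zeta|\leq\rho_{j+1}$, the weights $p_a=\psi(\zeta/\zeta_a)/J$ lie in $[0,4s/J]$. By orthogonality of roots of unity, $\sum_ap_a\zeta_a^l=\zeta^l$ for $0\leq l\leq K$. Hence
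\[
\sum_ap_a=1\qquad\text{and}\qquad T(\zeta)=\sum_ap_aT(\zeta_a).
\]

Now assume \eqref{eq:halve}. Let $E_a$ be the positive part of the Hermitian matrix $N_j^*T(\zeta_a)^*T(\zeta_a)N_j-I$, and let $E=J^{-1}\sum_aE_a$. Since $\|E_a\|\leq\alpha_j$, the inequality $\tr E>r\alpha_j$ forces some $E_a$ to have rank greater than $r$, and then $\sigma_{r+1}(T(\zeta_a))>1$. We stop with this certificate if $\tr E>2r\alpha_j$.

Otherwise, discard the eigenvectors for the $32rs$ largest eigenvalues of $E$ (all of them, if there are fewer). Let $N_{j+1}$ be $N_j$ times the matrix of remaining eigenvectors. The remaining eigenvalues are at most $\alpha_j/(16s)$. For a unit vector $v$ in the span of these eigenvectors and $|\zeta|\leq\rho_{j+1}$, convexity gives
\[
\|T(\zeta)N_jv\|^2\leq\sum_ap_a\|T(\zeta_a)N_jv\|^2\leq1+4s\,v^*Ev\leq1+\tfrac14\alpha_j.
\]
This proves \eqref{eq:halve} for $j+1$, with $\tfrac14\alpha_j$ to spare.
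\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compress}]
Apply Lemma~\ref{lem:deflate} with $r=k+1$ and with $N_0$ spanning the null space of $Y_0^*$. Either (i) holds or we obtain $N$. Complete $N$ to a unitary matrix $[M\ N]$, so that $M$ has $\bigO((k+1)L^2)$ columns. Let $U$ be an orthonormal basis for the columns of $X_0,T_0M,\ldots,T_dM$. Put $S(\zeta)=T(\zeta)N$ and $\theta=1+2\tau$, and define
\[
\Phi(\zeta,\xi)=\big(\theta^2I-S(\bar\xi)^*S(\zeta)\big)^{-1}S(\bar\xi)^*.
\]
As $\|S\|\leq1+\tau$ on the unit disk, $\Phi$ is holomorphic on the unit bidisk, with norm at most $(1+\tau)/(\theta^2-(1+\tau)^2)\leq\tau^{-1}$. Its Taylor coefficients obey the same bound.

Let $p=3L+4$, and let $\xi_1,\ldots,\xi_p$ be the roots of $(2\xi)^p=1$. Let $\widetilde\Phi$ be the polynomial of degree less than $p$ in each variable that interpolates $\Phi$ at the points $(\xi_a,\xi_b)$. For $|\zeta|,|\xi|\leq\tfrac12$, both $\zeta^i\xi^j$ and its interpolant have modulus at most $2^{-i-j}$, and so
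\begin{equation}\label{eq:interp}
\|\Phi(\zeta,\xi)-\widetilde\Phi(\zeta,\xi)\|\leq2\tau^{-1}\sum_{\max(i,j)\geq p}2^{-i-j}\leq16\tau^{-1}2^{-p}=\tau^2.
\end{equation}
Take $W$ to be an orthonormal basis for the columns of $M$ and of the $p^2$ matrices $N\Phi(\xi_a,\xi_b)U$. It has the stated number of columns.

Let $G$ be as in (ii), and let $Mv_1+Nv_2$ be a unit vector attaining $\|G\|$. Then $GN=S(\zeta)$, while $y=GMv_1$ lies in the range of $U$ and has norm at most $\tau^{-1}$. Consider
\[
q(u)=\|G(Mv_1+Nu)\|^2-\theta^2\|Mv_1+Nu\|^2=\|y+S(\zeta)u\|^2-\theta^2\big(\|v_1\|^2+\|u\|^2\big).
\]
This quadratic is strictly concave. Its maximizer is $u_\star=\Phi(\zeta,\bar\zeta)y$, and $q(u)\geq q(u_\star)-\theta^2\|u-u_\star\|^2$. Also $q(u_\star)\geq q(v_2)=\|G\|^2-\theta^2\geq2\tau$. By \eqref{eq:interp}, $u=\widetilde\Phi(\zeta,\bar\zeta)y$ is within $\tau$ of $u_\star$, whence
\begin{equation}\label{eq:margin}
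q(u)\geq2\tau-\theta^2\tau^2\geq\tau.
\end{equation}
Finally, $u$ is a linear combination of the vectors $\Phi(\xi_a,\xi_b)y$, so $Mv_1+Nu$ is in the range of $W$. Thus $\|GW\|>\theta$.
\end{proof}

\section{A divide-and-conquer algorithm for $w(A)$}\label{sec:fast}
We begin by moving to a nearby matrix whose eigendecomposition is known exactly.

\begin{lemma}\label{lem:pre}
Given $\|A\|\leq1$ and $\eps\in(0,1)$, in expected time $\softO(n^\omega)$ one can compute a rational $X$, a rational diagonal $D$, and numbers $\kappa\geq n$ and $\delta\leq\eps$, with $\kappa$ and $\delta^{-1}$ polynomially bounded in $n/\eps$, such that $A'=XDX^{-1}$ satisfies
\[
\|A-A'\|\leq\eps,\qquad\|X\|\|X^{-1}\|\leq\kappa,\qquad w(A')\geq\delta/(2\kappa),
\]
and the eigenvalues of $A'$ are at least $\delta$ apart.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:eig}(a) with accuracy $\eps/2$, and let $\delta$ be the largest power of two not exceeding $\eps/(2n\kappa)$. Move the diagonal entries of $D$, each by at most $n\delta$, to distinct points of $\delta(\mathbb{Z}+\ii\mathbb{Z})$. This changes $XDX^{-1}$ by at most $\eps/2$. The bound on $w(A')$ follows from the Bauer--Fike theorem and continuity of eigenvalues.
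\end{proof}

In \S\S\ref{sec:tree}--\ref{sec:glue}, $A=XDX^{-1}$ is such a matrix, so $\|A\|\leq2$, and we write $R(z)=(A-zI)^{-1}$. We fix rationals $\gamma$ and $\eta$, of bit length $\bigO(\log(n/\eps))$, with $0<\eta\leq\gamma\leq2$ and $\eta\leq1$.

\subsection{Subdividing the plane}\label{sec:tree}
An eigenvalue is \emph{near} a closed square $Q$, with center $z_Q$ and side $a$, if its distance from $z_Q$ is less than $8a$. Let $k_Q$ be the number of such eigenvalues. Start with the root square $[-4,4]+\ii[-4,4]$, which contains $\{f<\gamma\}$, and split a square into four whenever $k_Q\geq2$. The resulting tree has three properties.
\begin{enumerate}
\item A square that is split has $16a>\delta$. Thus all sides exceed $\delta/32$, and the depth is at most $h=\lceil\log_2(256/\delta)\rceil$.
\item Each eigenvalue is near $\bigO(1)$ squares of a given depth. Thus $\sum k_Q=\bigO(n)$ at each depth, and there are $\bigO(nh)$ squares in all. Also, $k_Q$ does not increase from parent to child.
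\item A leaf $Q$ touches $\bigO(1)$ other leaves. Indeed, if it touched one of side at most $a/4$, every eigenvalue near the parent of that leaf would be within $6a$ of $z_Q$, forcing $k_Q\geq2$.
\end{enumerate}
Let $\varrho=\min(\eta,\delta/32)$, and let $L$ be the least integer with
\begin{equation}\label{eq:L}
2^L\geq\max(5\kappa/\varrho,\ 100h/\eta).
\end{equation}
Then $L=\bigO(\log(n/\eps))$. As before, $\tau=2^{-L}$.

\subsection{Local models of small order}

\begin{theorem}\label{thm:models}
In expected time $\softO(n^\omega)$, one can either certify that $w(A)\leq\gamma+\eta$, or compute for every leaf $Q$ a rational model $g_Q$, of order $\bigO(L^6)$ and bit size $\softO(1)$, such that
\begin{equation}\label{eq:models}
g_Q\geq f-\eta\ \text{ on }\C\qquad\text{and}\qquad g_Q<\gamma+\eta\ \text{ on }Q\cap\{f<\gamma\}.
\end{equation}
\end{theorem}
\begin{proof}
We argue in exact arithmetic here; Appendix~\ref{apdx} accounts for rounding. Let $\gamma_j=(1+4\tau)^j\gamma$. By \eqref{eq:L}, $\gamma_j\leq\gamma+\eta/10\leq3$ for $j\leq h$. Call $z$ \emph{active} if $f(z)<\gamma$ and $\dist(z,\Lambda(A))\geq\varrho$. Working down the tree, we assign to each square $Q$ of depth $j$ an isometry $V_Q$, with $\bigO((k_Q+1)L^5)$ columns, such that
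\begin{equation}\label{eq:invariant}
\gamma_j\|R(z)V_Q\|\geq1\qquad\text{for all active }z\in Q.
\end{equation}
At the root, take $V_Q=I$.

Let $Q$ have depth $j\geq1$ and side $a$, and let $V$ be the isometry of its parent. Write $z=z_Q+2a\zeta$, so that $|\zeta|\leq\tfrac12$ on $Q$. We split
\[
\gamma_jR(z)V=\gamma_jX\diag\big((\lambda_i-z)^{-1}\big)X^{-1}V
\]
into near and far parts, as in the fast multipole method \cite{GR87}. The $k=k_Q$ near eigenvalues contribute $X_0\Gamma(z)Y_0^*$, where $X_0$ holds the corresponding columns of $X$, $Y_0^*$ holds the corresponding rows of $X^{-1}V$, and $\Gamma(z)$ is diagonal. For every other eigenvalue,
\[
\frac1{\lambda-z}=\sum_{l\geq0}\frac{(2a\zeta)^l}{(\lambda-z_Q)^{l+1}},
\]
and the $l$th term has modulus at most $2^{-l}/(8a)$ on $|\zeta|\leq2$. Truncating the far part at degree $d=2L$ gives a polynomial $T$. Since $a>\varrho$, for $|\zeta|\leq2$ we have $\|T(\zeta)\|\leq2^L$ and, away from $\Lambda(A)$,
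\begin{equation}\label{eq:trunc}
\|G(z)-\gamma_jR(z)V\|\leq\tau,\qquad\text{where }G(z)=T(\zeta)+X_0\Gamma(z)Y_0^*.
\end{equation}
In fact, the truncation error is below $\tau/10$.

Apply Theorem~\ref{thm:compress}. In case (i), by continuity we may assume that the corresponding $z$ is not an eigenvalue. As $G(z)-T(\zeta)$ has rank at most $k$, we get $\sigma_2(G(z))>1$, and so $\gamma_j\sigma_2(R(z))>1-\tau$. By \eqref{eq:second},
\[
w(A)\leq1/\sigma_2(R(z))<\gamma_j/(1-\tau)\leq\gamma+\eta,
\]
and we stop. In case (ii), set $V_Q=VW$. For active $z\in Q$, \eqref{eq:invariant} for the parent and \eqref{eq:trunc} give
\[
1+3\tau\leq\|G(z)\|\leq3\kappa/\varrho+\tau\leq2^L.
\]
Hence $\|G(z)W\|\geq1+2\tau$, and \eqref{eq:invariant} for $Q$ follows from \eqref{eq:trunc}.

Now let $Q$ be a leaf, so that $k\leq1$. Let $Z$ be an orthonormal basis for the columns of $X_0,T_0W,\ldots,T_dW$ (or any unit vector, if these all vanish). It has $\bigO(L^6)$ columns. The model with $B=Z^*AZ$ and $C=AZ-ZB$ satisfies
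\[
g_Q(z)=\smin\big((A-zI)Z\big)\geq f(z).
\]
Let $z\in Q\cap\{f<\gamma\}$, and note that $\|A-zI\|\leq6$. If $z$ is active, there is a unit vector $v$ such that $y=G(z)Wv$ has norm at least 1. This $y$ is in the range of $Z$, and $\|(A-zI)y\|\leq\gamma_j+6\tau$ by \eqref{eq:trunc}. If $z$ is not active, it is within $\varrho$ of an eigenvalue. That eigenvalue is near $Q$, so its eigenvector is in the range of $Z$ and $g_Q(z)<\varrho\leq\gamma$. In both cases, $g_Q(z)\leq\gamma+\eta/2$.

It remains to bound the cost. At each depth, the matrices that must be multiplied by $X^{-1}$, $X$, or $A$ have $\softO(n)$ columns in total, by property~2. We place them side by side and perform these products together, at cost $\softO(n^\omega)$. For a square whose parent has $k'$ near eigenvalues, the remaining work consists of $\softO(1)$ Hermitian eigendecompositions of order $\softO(k')$ and $\softO(1)$ products with one dimension at most $n$ and the other two $\softO(k')$. This costs $\softO(n(k')^{\omega-1})\leq\softO(n^{\omega-1}k')$. Summing over the squares with property~2 gives $\softO(n^\omega)$.
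\end{proof}

\begin{keyremark}
Approximating $f$ by $\smin((A-zI)Z)$ is a familiar reduced basis technique; see \cite{Sir19,MMG24}. What is needed here is an a priori bound on the size of $Z$, even when many singular values are clustered near $\gamma$. Lemma~\ref{lem:deflate} supplies one as long as few of them actually fall below that level. For Wilkinson's problem this condition costs nothing, because by \eqref{eq:second}, any failure of the compression is itself an upper bound for $w(A)$.
\end{keyremark}

\subsection{Assembling the globality certificate}\label{sec:glue}

\begin{theorem}\label{thm:cert}
In expected time $\softO(n^\omega)$, one can certify either $w(A)\geq\gamma$ or $w(A)\leq\gamma+5\eta$.
\end{theorem}
\begin{proof}
We may assume that Theorem~\ref{thm:models} returns the models. For every two touching leaves $Q$ and $Q'$, use \eqref{eq:ham} to choose a rational point in each component of
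\begin{equation}\label{eq:interface}
Q\cap Q'\cap\{g_Q<\gamma+\eta\}\cap\{g_{Q'}<\gamma+\eta\}.
\end{equation}
Let $P_Q$ consist of the points chosen for the pairs involving $Q$, together with any eigenvalue in $Q$. Then $P_Q\subset\{g_Q<\gamma+\eta\}$, and $|P_Q|=\softO(1)$ by property~3. Apply Theorem~\ref{thm:test} to each $g_Q$ and $P_Q$, with level $\gamma+\eta$ and tolerance $\eta$. Then merge all classes that share a point. There are $\softO(n)$ tests, each of cost $\softO(1)$.

Suppose that two eigenvalues end up in one class. They are then joined by a chain of connected sets, each contained in some $\{g_Q<\gamma+4\eta\}\subset\{f<\gamma+5\eta\}$. These sets may leave $Q$, which is harmless since the first inequality in \eqref{eq:models} holds everywhere. By Theorem~\ref{thm:ab}(a), $w(A)\leq\gamma+5\eta$.

Conversely, if $w(A)<\gamma$, then a polygonal path in $\{f<\gamma\}$ joins two eigenvalues. Cut it into finitely many arcs, each inside one leaf, with consecutive leaves distinct. By \eqref{eq:models}, an arc in $Q$ lies in $\{g_Q<\gamma+\eta\}$. Each cut point thus lies in a set \eqref{eq:interface}, and is joined within that set to a chosen point. By Theorem~\ref{thm:test}(a), the two eigenvalues end up in one class. Hence, if no two do, then $w(A)\geq\gamma$.
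\end{proof}

\begin{algorithm}[ht]
\caption{Trisection for the Wilkinson distance}\label{alg:tri}
\begin{algorithmic}[1]
\REQUIRE $A\in\C^{n\times n}$ with $\|A\|\leq1$, and $\eps\in(0,1)$.
\ENSURE $\widetilde w$ with $|\widetilde w-w(A)|\leq\eps$.
\STATE Replace $A$ by the matrix of Lemma~\ref{lem:pre} for accuracy $\eps/2$
\STATE $w_-\gets0$, $w_+\gets2$
\WHILE{$w_+-w_->\eps/2$}
\STATE $\eta\gets(w_+-w_-)/15$, $\gamma\gets w_-+5\eta$
\IF{Theorem~\ref{thm:cert} certifies $w(A)\geq\gamma$}
\STATE $w_-\gets\gamma$
\ELSE
\STATE $w_+\gets\gamma+5\eta$
\ENDIF
\ENDWHILE
\RETURN $\widetilde w=w_+$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Line 1 of Algorithm~\ref{alg:tri} changes $w(A)$ by at most $\eps/2$. Afterwards, $[w_-,w_+]$ always contains $w(A)$, and each iteration removes at least a third of it. There are $\bigO(\log(2/\eps))$ iterations, all with $\eta>\eps/30$.
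\end{proof}

\section{Computing a nearest matrix}\label{sec:nearest}
The certificate shows that components have merged, but not where the saddle point is. We recover it from values of $w$, using the standard fact that a squared Euclidean distance function is semiconcave.

Apply Lemma~\ref{lem:pre} with accuracy $\eps/(8n)$, and round the resulting matrix with spectral norm error at most $w_0=\delta/(4\kappa)$. This moves $A$ by at most $\eps/4$ in the Frobenius norm. It therefore suffices to reach accuracy $\eps/2$ for a rational $A$ with $\|A\|\leq2$ and $w(A)\geq w_0$. By scaling, Algorithm~\ref{alg:tri} applies to all matrices of bounded norm. Let $\beta$ be a sufficiently small constant multiple of $\eps w_0$. All implied constants in the error bounds below are absolute.

\begin{lemma}\label{lem:saddle}
In expected time $\softO(n^\omega)$, one can compute $\tilde z\in\C$ and a real $\tilde\sigma=w(A)+\bigO(\beta^2)$ such that $M=A-\tilde zI$ satisfies
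\[
Mv=\tilde\sigma u+\bigO(\beta^2)\qquad\text{and}\qquad M^*u=\tilde\sigma v+\bigO(\beta^2)
\]
for some orthonormal vectors $u,v$.
\end{lemma}
\begin{proof}
Let $t$ be the largest power of two not exceeding $\beta^2w_0^2/n$. Put $A_s=A+sA^2$ and $\varphi(s)=w(A_s)^2$, and let $s$ range over the grid $\{t^2(j+\ii k):1\leq j,k\leq1/t\}$. Then $\|A_s-A\|=\bigO(t)$ and $\sigma=w(A_s)\geq w_0/2$. Take $z,u,v$ from Theorem~\ref{thm:ab}(b) for $A_s$. As $u^*v=0$,
\begin{equation}\label{eq:z}
u^*A^2v+\bigO(t)=u^*A_s^2v=(zu^*+\sigma v^*)(zv+\sigma u)=2z\sigma.
\end{equation}
Since $A_s-\sigma uv^*$ has a multiple eigenvalue, for $p\in\{t^2,\ii t^2\}$ we have
\[
\varphi(s\pm p)\leq\|\sigma uv^*\pm pA^2\|_F^2=\varphi(s)\pm2\sigma\,\Re(p\,u^*A^2v)+t^4\|A^2\|_F^2.
\]
These two inequalities confine $2\sigma\,\Re(p\,u^*A^2v)$ to an interval, determined by values of $\varphi$, of length
\[
\Delta_p(s)=2\varphi(s)-\varphi(s+p)-\varphi(s-p)+2t^4\|A^2\|_F^2\geq0.
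\]
Along a grid line in the direction $p$, the second differences telescope to $\bigO(t^2)$, because $w$ is Lipschitz. The average of $\Delta_p$ over the grid is thus $\bigO(t^3+nt^4)=\bigO(t^3)$. By Markov's inequality, both lengths are $\bigO(t^3)$ for at least half of the grid points.

We sample $s$ at random and compute the five values of $\varphi$ to accuracy $t^3$, until such a point is recognized. Then $\sigma u^*A^2v$ is known to within $\bigO(t)$. By \eqref{eq:z} and $|z|=\bigO(1)$, $z$ is known to within $\bigO(t/w_0^2)=\bigO(\beta^2)$. Take $\tilde z$ and $\tilde\sigma$ to be the computed values of $z$ and $\sigma$.
\end{proof}

The smallest singular value of $M$ may be multiple or nearly so, and we must still select singular vectors that are almost orthogonal. This is an inverse numerical range problem, which we solve by a bisection variant of the approach of \cite{Car09}.

\begin{lemma}\label{lem:range}
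Let $N$ be square with $\|N\|\leq1$, and suppose that its numerical range contains a point of modulus at most $b\in(0,\tfrac12)$. A unit vector $x$ with $|x^*Nx|\leq4b$ can be found using $\bigO(\log(1/b))$ Hermitian eigendecompositions.
\end{lemma}
\begin{proof}
Keep a list of unit vectors $x$, starting with any one, and let $\mathcal{P}$ be the convex hull of their values $x^*Nx$. While $\dist(0,\mathcal{P})>3b$, the unimodular $\xi$ with $\Re(\bar\xi p)>2b$ for all $p\in\mathcal{P}$ form an arc. Its length is at least $b$, as it contains every $\xi$ within $b$ of the direction of the point of $\mathcal{P}$ nearest to zero. Let $\xi$ be its midpoint, and add to the list an approximate eigenvector for the smallest eigenvalue of the Hermitian part of $\bar\xi N$. That eigenvalue is at most $b$, so the new arc excludes $\xi$ and is at most half as long.

After $\bigO(\log(1/b))$ steps, some convex combination of three listed values has modulus at most $3b$. By the Toeplitz--Hausdorff theorem, it is attained by a unit vector in the span of the three vectors. Approximating such a vector is a problem in a bounded number of real variables, solvable in time polynomial in the bit length \cite{BPR06}.
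\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Take $M,\tilde\sigma,u,v$ as in Lemma~\ref{lem:saddle}. Let the isometry $\begin{bsmallmatrix}U\\V\end{bsmallmatrix}$ span the eigenvectors of $\begin{bsmallmatrix}0&M\\M^*&0\end{bsmallmatrix}$ whose eigenvalues are within $\beta$ of $\tilde\sigma$. The unit vector $2^{-1/2}\begin{bsmallmatrix}u\\v\end{bsmallmatrix}$ has residual $\bigO(\beta^2)$, so it is within $\bigO(\beta)$ of this span. Hence the numerical range of $U^*V$ contains a point of modulus $\bigO(\beta)$. Lemma~\ref{lem:range} gives a unit vector $x$ such that $\tilde u=Ux$ and $\tilde v=Vx$ satisfy
\[
\tilde u^*\tilde v=\bigO(\beta),\qquad M\tilde v=\tilde\sigma\tilde u+\bigO(\beta),\qquad M^*\tilde u=\tilde\sigma\tilde v+\bigO(\beta).
\]
Evaluating $\tilde u^*M\tilde v$ in two ways shows that $\|\tilde u\|^2$ and $\|\tilde v\|^2$ are both $\tfrac12+\bigO(\beta/w_0)$. Round the two vectors to rational ones, orthogonalize them exactly, and let $\hat u,\hat v$ be their normalizations. The projectors $\hat u\hat u^*$ and $\hat v\hat v^*$ are rational, and so is
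\[
\widehat A=\tilde zI+(I-\hat u\hat u^*)M(I-\hat v\hat v^*).
\]
Its eigenvalue $\tilde z$ has orthogonal left and right eigenvectors $\hat u,\hat v$, and is therefore multiple. Finally,
\[
\|A-\widehat A\|_F\leq\|M\hat v\|+\|(I-\hat v\hat v^*)M^*\hat u\|\leq w(A)+\bigO(\beta/w_0)\leq w(A)+\eps/2.\qedhere
\]
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}
Although Wilkinson's problem is nonconvex, it can be solved globally, for every matrix and in both the spectral and Frobenius norms, in nearly matrix multiplication time. The pair test of \S\ref{sec:test} decides connectivity using only eigenvalue computations, with no assumption of general position. The exponent $\omega$ comes from the compression of \S\ref{sec:compress}, which could also be combined with other polynomial-time connectivity tests.

Our result is a worst-case complexity bound. The power of the logarithm is large, and we have neither optimized it nor implemented the method. The arguments also depend on allowing arbitrary complex perturbations, and they do not cover the real or structured versions of the problem.

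\begin{thebibliography}{BGMN15}

\bibitem[AB05]{AB05} R.~Alam and S.~Bora. On sensitivity of eigenvalues and eigendecompositions of matrices. \emph{Linear Algebra Appl.}, 396:273--301, 2005.

\bibitem[ABBO11]{ABBO11} R.~Alam, S.~Bora, R.~Byers, and M.~L. Overton. Characterization and construction of the nearest defective matrix via coalescence of pseudospectral components. \emph{Linear Algebra Appl.}, 435:494--513, 2011.

\bibitem[AFS14]{AFS14} R.~O. Akinola, M.~A. Freitag, and A.~Spence. The calculation of the distance to a nearby defective matrix. \emph{Numer. Linear Algebra Appl.}, 21:403--414, 2014.

\bibitem[BGKS23]{BGKS23} J.~Banks, J.~Garza-Vargas, A.~Kulkarni, and N.~Srivastava. Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time. \emph{Found. Comput. Math.}, 23:1959--2047, 2023.

\bibitem[BGMN15]{BGMN15} P.~Butt\`a, N.~Guglielmi, M.~Manetta, and S.~Noschese. Differential equations for real-structured defectivity measures. \emph{SIAM J. Matrix Anal. Appl.}, 36:523--548, 2015.

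\bibitem[BLO04]{BLO04} J.~V. Burke, A.~S. Lewis, and M.~L. Overton. Pseudospectral components and the distance to uncontrollability. \emph{SIAM J. Matrix Anal. Appl.}, 26:350--361, 2004.

\bibitem[BPR06]{BPR06} S.~Basu, R.~Pollack, and M.-F. Roy. \emph{Algorithms in Real Algebraic Geometry}. Springer, second edition, 2006.

\bibitem[Bye88]{Bye88} R.~Byers. A bisection method for measuring the distance of a stable matrix to the unstable matrices. \emph{SIAM J. Sci. Statist. Comput.}, 9:875--881, 1988.

\bibitem[Car09]{Car09} R.~Carden. A simple algorithm for the inverse field of values problem. \emph{Inverse Problems}, 25:115019, 2009.

\bibitem[DDHK07]{DDHK07} J.~Demmel, I.~Dumitriu, O.~Holtz, and R.~Kleinberg. Fast matrix multiplication is stable. \emph{Numer. Math.}, 106:199--224, 2007.

\bibitem[DDR$^+$22]{DDR22} D.~N. Diatta, S.~Diatta, F.~Rouillier, M.-F. Roy, and M.~Sagraloff. Bounds for polynomials on algebraic numbers and application to curve topology. \emph{Discrete Comput. Geom.}, 67:631--697, 2022.

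\bibitem[Dem87]{Dem87} J.~W. Demmel. On condition numbers and the distance to the nearest ill-posed problem. \emph{Numer. Math.}, 51:251--289, 1987.

\bibitem[GMO$^+$06]{GMO06} M.~Gu, E.~Mengi, M.~L. Overton, J.~Xia, and J.~Zhu. Fast methods for estimating the distance to uncontrollability. \emph{SIAM J. Matrix Anal. Appl.}, 28:477--502, 2006.

\bibitem[GR87]{GR87} L.~Greengard and V.~Rokhlin. A fast algorithm for particle simulations. \emph{J. Comput. Phys.}, 73:325--348, 1987.

\bibitem[Gu00]{Gu00} M.~Gu. New methods for estimating the distance to uncontrollability. \emph{SIAM J. Matrix Anal. Appl.}, 21:989--1003, 2000.

\bibitem[Hay89]{Hay89} W.~K. Hayman. \emph{Subharmonic Functions, Vol.~2}. Academic Press, 1989.

\bibitem[LP11]{LP11} A.~S. Lewis and C.~H.~J. Pang. Level set methods for finding critical points of mountain pass type. \emph{Nonlinear Anal.}, 74:4058--4082, 2011.

\bibitem[Mal99]{Mal99} A.~N. Malyshev. A formula for the 2-norm distance from a matrix to the set of matrices with multiple eigenvalues. \emph{Numer. Math.}, 83:443--454, 1999.

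\bibitem[Men11]{Men11} E.~Mengi. Locating a nearest matrix with an eigenvalue of prespecified algebraic multiplicity. \emph{Numer. Math.}, 118:109--135, 2011.

\bibitem[Mit20]{Mit20} T.~Mitchell. Computing the Kreiss constant of a matrix. \emph{SIAM J. Matrix Anal. Appl.}, 41:1944--1975, 2020.

\bibitem[MMG24]{MMG24} M.~Manucci, E.~Mengi, and N.~Guglielmi. Uniform approximation of eigenproblems of a large-scale parameter-dependent Hermitian matrix. arXiv:2409.05791, 2024.

\bibitem[NNP25]{NNP25} V.~Noferini, L.~Nyman, and F.~Poloni. Nearest matrix with multiple eigenvalues by Riemannian optimization. arXiv:2509.26344, 2025.

\bibitem[NP26]{NP26} V.~Noferini and F.~Poloni. Matrix nearness problems revisited. arXiv:2610.40313, 2026.

\bibitem[Sha24]{Sha24} R.~Shah. Fast Hermitian diagonalization with nearly optimal precision. arXiv:2408.09880, 2024.

\bibitem[Sir19]{Sir19} P.~Sirkovi\'c. A reduced basis approach to large-scale pseudospectra computation. \emph{Numer. Linear Algebra Appl.}, 26:e2222, 2019.

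\bibitem[UKG23]{UKG23} A.~Yu. Uteshev, E.~A. Kalinina, and M.~V. Goncharova. Distance evaluation to the set of defective matrices. arXiv:2303.07235, 2023.

\bibitem[Wil65]{Wil65} J.~H. Wilkinson. \emph{The Algebraic Eigenvalue Problem}. Clarendon Press, 1965.

\bibitem[Wil84]{Wil84} J.~H. Wilkinson. On neighbouring matrices with quadratic elementary divisors. \emph{Numer. Math.}, 44:1--21, 1984.

\end{thebibliography}

\appendix
\section{Rounding errors and bit complexity}\label{apdx}
The tests of \S\ref{sec:test} and \S\ref{sec:glue} are exact. Here we check that the other steps need only polylogarithmic precision.

\paragraph{Eigensolvers.}
We run the algorithms of Theorem~\ref{thm:eig} with a polynomially smaller tolerance, verify their outputs through Frobenius norms of residuals, and repeat on failure. This makes the outputs always correct. Matrices of bounded order, for which the probability in Theorem~\ref{thm:eig}(a) is of no use, are handled by the methods of \cite{BPR06} for a bounded number of variables. For such matrices, a diagonalization with $\kappa$ polynomial in $1/\eps$ exists, by separating the diagonal entries of a Schur form.

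\paragraph{Primitives.}
Scale $X$ so that $1\leq\|X\|_F\leq2$. All matrices in the proof of Theorem~\ref{thm:models} then have norm $2^{\bigO(L)}$, including $\Gamma(z)$ at active points. Let $e=2^{-c_0L}$ for a large constant $c_0$. Call an error \emph{negligible} if it is at most $2^{\bigO(L)}e$, with the implied constant independent of $c_0$.

Matrix products can be computed with negligible error at the costs used above \cite{DDHK07}. After replacing $U$ by its polar factor, the output of Theorem~\ref{thm:eig}(b) is an exact eigendecomposition of a negligibly perturbed input. This provides the remaining operations:
\begin{itemize}
\item positive parts, since taking the positive part is 1-Lipschitz in the Frobenius norm;
\item inverses of norm $2^{\bigO(L)}$, via $F^{-1}=(F^*F)^{-1}F^*$;
\item orthogonal complements, from the eigenvectors of a projector;
\item bases for the columns of a matrix $F$, by diagonalizing $F^*F$ to accuracy $e^5$, keeping the eigenvectors with eigenvalue above $e^2$, and normalizing their images under $F$.
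\end{itemize}
The last operation gives a near-isometry with no more columns than $F$, whose range contains the columns of $F$ up to negligible error. Thus no exact rank decisions are made. We assert \eqref{eq:halve} and \eqref{eq:invariant} for the exact polar factors of the computed near-isometries, and re-establish them at each step, so errors do not compound.

\paragraph{Margins.}
We define $T$ by its computed coefficients. Then \eqref{eq:trunc} still holds, as the truncation error is below $\tau/10$. In Lemma~\ref{lem:deflate}, $E$ has negligible error. If its computed trace exceeds $2r\alpha_j$, its true trace exceeds $r\alpha_j$, so the certificate is valid. Otherwise, the error is absorbed by the spare amount $\alpha_j/4\geq\tau/2$.

In Theorem~\ref{thm:compress}, three relations now hold only up to negligible error: $GN=S(\zeta)$, the membership of $y$ in the range of $U$, and the membership of $Mv_1+Nu$ in the range of $W$. All vectors involved have norm $2^{\bigO(L)}$. The value in \eqref{eq:margin} therefore changes negligibly and remains positive.

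At a leaf, the vectors used to bound $g_Q$ have norm at least $2^{-\bigO(L)}$ and are negligibly far from the range of $Z$. Rounding $B$ and $C$ changes $g_Q$ negligibly and uniformly on $\C$, and $C^*C$ is then formed exactly. These errors are absorbed by the margins $\eta$ and $\eta/2$ left in the two inequalities of \eqref{eq:models}.

Finally, the decompositions in \S\ref{sec:nearest} are used only through residual bounds with tolerance $\beta^2$ or larger. Computing them to accuracy $\beta^3$ changes only the implied constants.

\end{document}
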